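\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Lyapunov spectrum and common factors]{Lyapunov spectrum when the past and the future have no common factor}
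\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bader and Furman proved that, for a stationary random walk whose past and future are asymptotically independent, the Lyapunov spectrum is simple and continuous at Zariski dense representations. We show that under a first moment condition it is continuous at every representation. No independence is needed for this: it suffices that the ideal past and the ideal future have no common factor. On finitely generated groups the law of the walk may vary as well, provided its entropy and first moment converge.

If the ideal past and future have no common factor and are not mutually singular, then the spectrum of an integrable Zariski dense representation lies in the interior of Benoist's limit cone. Examples show that neither the moment condition nor either condition on the past and future can be dropped.
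\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a locally compact second countable group, and let $m$ be a probability measure on $X=\Gamma^\Z$ invariant under the shift $T$. Bader and Furman \cite{BF} call such a system a \textbf{Greg}, and study the products
\[ w_n(x)=x_{n-1}\cdots x_1x_0 \]
through their images in Lie groups. (They start from any invertible system with a map $w:X\to\Gamma$. Passing to the process $w(T^nx)$ changes none of the notions below.)

Let $G$ be a connected semisimple real Lie group with finite center, and let $\kappa:G\to\fa^+$ be its Cartan projection. We give $\Hom(\Gamma,G)$ the compact-open topology. A representation $\rho$ is \textbf{integrable} if $\|\kappa(\rho(x_0))\|\in L^1(m)$, and a family of representations is \textbf{uniformly integrable} if these functions are. For ergodic $m$ and integrable $\rho$, the \textbf{Lyapunov spectrum} is the a.e.\ limit
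\[ \Lambda(\rho)=\lim_{n\to\infty}\tfrac1n\,\kappa(\rho(w_n(x)))\in\fa^+. \]
It is \textbf{simple} if it lies in the interior $\fa^{++}$ of $\fa^+$.

The main theorem of \cite{BF} assumes that the past and the future are asymptotically independent. It asserts that $\Lambda$ is simple at Zariski dense representations, that it is continuous at such representations within uniformly integrable families, and that it is non-zero unless $\rho(\Gamma)$ lies in a compact extension of a solvable group. We weaken the hypothesis of all three assertions and strengthen the first two conclusions.

\subsection{Statement of the main results}
Write $\cP=\sigma(x_n:n<0)$ and $\cF=\sigma(x_n:n\ge0)$. Equip $X\times\Gamma$ with the product of $m$ and a probability measure in the Haar class. The transformation $\widetilde T(x,g)=(Tx,gx_0^{-1})$ commutes with left translations, so its space of ergodic components $E$ is a $\Gamma$-space. The $\widetilde T$-invariant functions that depend only on $(\cP,g)$, respectively $(\cF,g)$, define two factors of $E$. These are the \textbf{ideal past} $(E_-,\eta_-)$ and the \textbf{ideal future} $(E_+,\eta_+)$ of \cite{BF}. Let $\eta$ be their joint law on $E_-\times E_+$. The Greg is \textbf{Apafic} if $\eta$ is equivalent to $\eta_-\times\eta_+$; this is the hypothesis of \cite{BF}.

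\begin{defn}
A Greg is \textbf{coprime} if every measurable function on $E$ that factors through both $E_-$ and $E_+$ is constant. It is \textbf{partially independent} if $\eta$ and $\eta_-\times\eta_+$ are not mutually singular.
\end{defn}

Apafic Gregs have both properties, by Fubini's theorem. Coprime Gregs are ergodic, but their past and future may be mutually singular (\S\ref{ex:wall}).

When $\Gamma$ is compactly generated, $\ell$ denotes the word length for a compact symmetric generating neighborhood of the identity. The Greg has \textbf{finite first moment} if $\int\ell(x_0)\,dm<\infty$, and then every representation is integrable. For Zariski dense $\rho$, we denote by $L_\rho\subset\fa^+$ Benoist's \textbf{limit cone} of $\rho(\Gamma)$, recalled in \S\ref{s:ss}.

\begin{mthm}\label{A}
Consider a coprime Greg on $\Gamma$, and let $G$ be as above.
\begin{enumerate}
\item Assume that the Greg is partially independent, and let $\rho$ be integrable and Zariski dense. Then $\Lambda(\rho)$ lies in the interior of $L_\rho$; in particular it is simple. Moreover, $\Lambda$ is continuous at $\rho$ within any uniformly integrable family.
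\item Assume that $\Gamma$ is compactly generated and the first moment is finite. Then $\Lambda:\Hom(\Gamma,G)\to\fa^+$ is continuous at every representation.
\item If $\rho$ is integrable and $\Lambda(\rho)=0$, then $\rho(\Gamma)$ lies in a compact extension of a solvable group.
\end{enumerate}
\end{mthm}

Part (2) is our principal result. For discrete groups we can also vary the process. Write $h(m)=H_m(x_0\mid\cP)$ for its entropy, and $\lambda_1\ge\dots\ge\lambda_d$ for the Lyapunov exponents of a linear representation.

\begin{mthm}\label{B}
Let $\Gamma$ be finitely generated, and let $m$ define a coprime Greg with finite first moment. Let $m_i$ be ergodic measures that converge to $m$ on cylinder sets and satisfy
\[ \int\ell(x_0)\,dm_i\to\int\ell(x_0)\,dm,\qquad h(m_i)\to h(m). \]
If $\rho_i\to\rho$ in $\Hom(\Gamma,\GL_d(\R))$, then $\lambda_k(m_i,\rho_i)\to\lambda_k(m,\rho)$ for $1\le k\le d$.
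\end{mthm}

Independence is replaced in the proofs by the following fact, which holds for every ergodic process of finite entropy.

\begin{mthm}\label{C}
Let $\Gamma$ be countable, let $m$ be ergodic with $H(x_0)<\infty$, and let $\rho:\Gamma\to\GL_d(\R)$ satisfy $\log\|\rho(x_0)^{\pm1}\|\in L^1(m)$. For $t\in\R$ put
\[ W_t(x)=\Big\{v:\ \limsup_{n\to\infty}\tfrac1n\log\|\rho(w_n(x))v\|<t\Big\}. \]
Then the largest $\cP$-measurable field of subspaces $U_t(x)\subset W_t(x)$ is also $\cF$-measurable.
\end{mthm}

In \S\ref{s:ex} we show that the hypotheses of Theorem~\ref{A} are needed.
\begin{itemize}
\item Simplicity fails for some finite-valued coprime Gregs. Thus simplicity, unlike continuity, needs more than coprimality.
\item Part (2) fails for an Apafic i.i.d.\ walk on a free group with finite moments of all orders $p<1$, even within a uniformly integrable family.
\item Part (2) fails for some ergodic two-valued Gregs that are not coprime.
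\end{itemize}

\subsection{Products of finitely many matrices}
A stationary process is \emph{completely nondeterministic} if $\cP\cap\cF$ is trivial modulo null sets.

\begin{cor}
Let $(x_n)$ be a completely nondeterministic process with values in $\{1,\dots,k\}$. Then all Lyapunov exponents of $A_{x_{n-1}}\cdots A_{x_0}$ are continuous functions of $(A_1,\dots,A_k)\in\GL_d(\R)^k$.
\end{cor}

\begin{proof}
View the process as a Greg on the free group generated by the letters that occur. A function $f(x,g)$ common to $E_-$ and $E_+$ does not depend on $x$. By $\widetilde T$-invariance it does not depend on $g$ either. So Theorem~\ref{B} applies.
\end{proof}

\subsection{Geodesic flows}
Let $M$ be a closed negatively curved manifold, with a Gibbs measure for its geodesic flow. By \cite[\S\S7--8]{BF}, a suitable cross section gives an Apafic Greg on $\pi_1(M)$ whose spectrum is a fixed positive multiple of that of the flow. The word length of its increment is at most linear in the return time, hence integrable. Theorem~\ref{A} gives the following.

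\begin{cor}
The Lyapunov spectrum over the geodesic flow is continuous on all of $\Hom(\pi_1(M),G)$. For Zariski dense $\rho$ it lies in the interior of $L_\rho$.
\end{cor}

\subsection{Background and context}
For i.i.d.\ products, continuity at irreducible laws is due to Furstenberg--Kifer \cite{FK} and Hennion \cite{Hen}, and our limiting argument follows theirs. Irreducibility was removed by Bocker--Viana \cite{BV} in dimension two and by Avila--Eskin--Viana \cite{AEV} in general. Barrientos \cite{Bar} has since proved pointwise H\"older estimates. For Bernoulli measures on a finite alphabet, Theorem~\ref{B} gives a different proof of \cite[Theorem A]{AEV}. It does not contain their theorem on general compactly supported laws, and it gives no modulus of continuity.

For dependent products without irreducibility, the closest results are those of Malheiro--Viana \cite{MV} for Markov measures and of Backes--Brown--Butler \cite{BBB} for measures with local product structure, both in dimension two. The principle that convergence of entropy can force convergence of exponents comes from smooth dynamics; see Buzzi--Crovisier--Sarig \cite{BCS} and Burguet--Liao--Tong \cite{BLT}.

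Simplicity for i.i.d.\ products is due to Guivarc'h--Raugi \cite{GR} and Gol'dsheid--Margulis \cite{GM}. Breuillard--Sert \cite{BS} used the central limit theorem to place the spectrum inside the limit cone, for i.i.d.\ products with a second moment. The approach of \cite{BF} is extended to groupoids in \cite{Grp}. Our proofs of parts (1) and (3) rely instead on Ledrappier's invariance principle \cite{Led}, and (3) is essentially his argument. It includes the case of a disconnected Zariski closure, for which one step is deferred in \cite{BF}.

Two other borrowed ideas should be named. The last step in the proof of Theorem~\ref{C} is a form of the principle that zero dimension forces zero entropy, as in Ledrappier--Young \cite{LY}. Proposition~\ref{ribet} is an archimedean analogue of Ribet's lemma \cite{Rib} on the choice of invariant lattices; see also Bella\"iche \cite{Bel}.

\subsection{Organization of the paper}
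Section~\ref{s:pre} collects known facts. Section~\ref{s:slow} proves Theorem~\ref{C}. Section~\ref{s:cop} studies coprime Gregs, and Section~\ref{s:rep} renormalizes convergent sequences of representations. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{s:main}. Section~\ref{s:ex} contains the examples.

\section{Preliminaries}\label{s:pre}

\subsection{Linear cocycles}
Measurability is understood modulo null sets. Put $\cF_k=\sigma(x_n:n\ge k)$. A map $f$ from $X$ to a $\Gamma$-space is \textbf{equivariant} if $f(Tx)=x_0f(x)$ a.e. It then defines the $\Gamma$-map $\widetilde f(x,g)=gf(x)$ on $E$, and every $\Gamma$-map on $E$ arises in this way. If $f$ is $\cP$-measurable, then $\widetilde f$ factors through $E_-$; likewise for $\cF$ and $E_+$.

Let $m$ be ergodic, let $\rho:\Gamma\to\GL(V)$ satisfy $\log\|\rho(x_0)^{\pm1}\|\in L^1$, and write $F_n=\rho(w_n)$, $F=F_1$. By Oseledets' theorem, $W_t$ is an equivariant $\cF$-measurable subspace. The top Oseledets space is an equivariant $\cP$-measurable complement to $W_{\lambda_1}$. We have $\lambda_1(\wedge^k\rho)=\lambda_1+\dots+\lambda_k$ and
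\begin{equation}\label{inf}
\lambda_1=\inf_{n\ge1}\frac1n\int\log\|F_n\|\,dm.
\end{equation}
The top exponent of a block triangular cocycle is the largest of those of its diagonal blocks \cite[Lemma 3.6]{FK}.

The operator $\nu\mapsto F(T^{-1}x)\nu(T^{-1}x)$ preserves the weak* compact convex set of $\cP$-measurable maps $X\to\Prob(\PP V)$. By the Markov--Kakutani theorem, this set contains an equivariant map. The same argument gives equivariant measures on any compact invariant subset of $\PP V$, and on the projectivized top Oseledets space. For equivariant $\nu$, the measure $M=\int\delta_x\times\nu(x)\,dm$ is invariant under $\widehat T(x,v)=(Tx,F(x)v)$. Birkhoff's theorem gives
\begin{equation}\label{furst}
\Phi(\rho,M):=\int\log\frac{\|F(x)v\|}{\|v\|}\,dM=\int\lim_{n}\frac1n\log\|F_n(x)v\|\,dM\le\lambda_1.
\end{equation}

\subsection{Three criteria for measurability}
The first criterion is the invariance principle. It applies to subbundles and quotient bundles after a measurable choice of orthonormal frames.

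\begin{theorem}[Ledrappier \cite{Led}; see also \cite{AV}]\label{IP}
Let $A:X\to\GL_r(\R)$ have integrable $\log\|A^{\pm1}\|$ and a single Lyapunov exponent. Let $\nu:X\to\Prob(\PP\R^r)$ satisfy $\nu(Tx)=A(x)\nu(x)$. If $A$ is $\cF$-measurable, so is $\nu$. If $A\circ T^{-1}$ is $\cP$-measurable, so is $\nu$.
\end{theorem}

The second is a case of the relative metric ergodicity of natural extensions \cite[\S2]{BF}.

\begin{lemma}\label{iso}
Let $f$ map $X$ to a separable metric space, with $f(Tx)=A(x)f(x)$ for bijective isometries $A(x)$. If $A$ is $\cF$-measurable, so is $f$. If $A\circ T^{-1}$ is $\cP$-measurable, so is $f$.
\end{lemma}

\begin{proof}
Choose $\cF_{-n}$-measurable maps $f_n\to f$ in probability. The maps $A(x)^{-1}\cdots A(T^{n-1}x)^{-1}f_n(T^nx)$ are $\cF$-measurable and also tend to $f$ in probability. For the second claim, reverse time.
\end{proof}

\begin{lemma}\label{step}
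Let $Y$ be a standard Borel $\Gamma$-space and $\nu:X\to\Prob(Y)$ an equivariant map. Let $(x,y)$ have law $\int\delta_x\times\nu(x)\,dm$. If $y$ and $x_{-1}$ are independent given $\cF$, then $\nu$ is $\cF$-measurable. If $y$ and $x_0$ are independent given $\cP$, then $\nu$ is $\cP$-measurable.
\end{lemma}

\begin{proof}
In the first case, by stationarity, $(x_{-1}\cdots x_{-j})^{-1}y$ and $x_{-j-1}$ are independent given $\cF_{-j}$. The prefactor is $\cF_{-j}$-measurable, so the same holds for $y$ and $x_{-j-1}$. Hence the law of $y$ given $\cF_{-j}$ does not depend on $j\ge0$. It converges to $\nu(x)$ by the martingale theorem. The second case is symmetric.
\end{proof}

\subsection{Semisimple groups}\label{s:ss}
Passing to the adjoint group, we regard $G$ as the identity component of a real algebraic group. There are irreducible proximal representations $V_1,\dots,V_l$ of $G$ whose highest weights $\chi_j$ form a basis of $\fa^*$. They carry Euclidean norms with $\log\|g\|_{V_j}=\chi_j(\kappa(g))$; see \cite[Chapter 6]{BQ}. Thus $\chi_j(\Lambda(\rho))$ is the top exponent on $V_j$.

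An element $g$ is loxodromic if its Jordan projection $\kappa_\infty(g)=\lim\kappa(g^n)/n$ lies in $\fa^{++}$. It is then proximal on each $V_j$. The limit cone $L_\rho$ is the smallest closed cone containing the Jordan projections of the loxodromic elements of $\rho(\Gamma)$.

\begin{theorem}[Benoist \cite{Ben}]\label{benoist}
If $\rho$ is Zariski dense, then $L_\rho$ is convex with non-empty interior, and $\kappa(\rho(\Gamma))$ stays within bounded distance of $L_\rho$.
\end{theorem}

\section{Slow subspaces}\label{s:slow}

\subsection{The part of a slow subspace determined by the past}
Fix any ergodic Greg, an integrable representation on a Euclidean space $V$, and $t\in\R$. Write $W=W_t$. Let $\Pi(x)$ be the orthogonal projection onto $W(x)^\perp$, and set
\[ Q=\mathbb E(\Pi\mid\cP),\qquad U=U_t=\ker Q. \]
A bounded $\cP$-measurable vector field $u$ satisfies $\mathbb E\langle\Pi u,u\rangle=\mathbb E\langle Qu,u\rangle$. So it lies in $W$ a.e.\ if and only if it lies in $U$ a.e. Hence $U$ is the largest $\cP$-measurable subspace of $W$. In particular $F(T^{-1}x)U(T^{-1}x)\subset U(x)$. The two dimensions have the same distribution, so $U$ is equivariant, and its dimension is constant.

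\begin{lemma}\label{lower}
If $U_t=0$, then $\Phi(\rho,M)\ge t$ for every $\widehat T$-invariant measure $M=\int\delta_x\times\nu(x)\,dm$ with $\cP$-measurable $\nu$.
\end{lemma}

\begin{proof}
Let $\widehat\cP$ be the $\sigma$-algebra generated by $\cP$ and $v$. The $\sigma$-algebras $\widehat T^{-n}\widehat\cP$ increase to the full one. An invariant set can be approximated by sets in $\widehat T^{-n}\widehat\cP$, hence, after applying $\widehat T^n$, by sets in $\widehat\cP$. Thus the invariant set $Z=\{v\in W(x)\}$ belongs to $\widehat\cP$.

Take $\|v\|=1$. As $v$ and $x$ are independent given $\cP$, we have $\mathbb E(\langle\Pi v,v\rangle\mid\widehat\cP)=\langle Qv,v\rangle$. Therefore $\int_Z\langle Qv,v\rangle\,dM=0$. Since $Q$ is positive definite, $M(Z)=0$. Now apply \eqref{furst}.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
We will recover $U$ with exponential accuracy from data carrying only $o(n)$ information about $x$. We then show that any dependence of $U$ on $x_{-1}$, given the future, would make this information grow linearly.

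We may assume $0\ne W\ne V$. Let $4c>0$ be the gap between the smallest exponent that is $\ge t$ and the largest that is $<t$. For subspaces of equal dimension, let $d(\cdot,\cdot)$ be the norm of the difference of their orthogonal projections. An invertible map $B$ is $\|B\|\|B^{-1}\|$-Lipschitz for this metric.

\emph{Step 1: approximating $W$.}
Let $W^n(x)$ be spanned by the right singular vectors of $F_n(x)$ for its $\dim W$ smallest singular values. It depends only on $x_0,\dots,x_{n-1}$. For a unit vector $v\in W(x)$, the component orthogonal to $W^n(x)$ has norm at most $\|F_n(x)|_{W(x)}\|$ divided by the smallest remaining singular value. By Oseledets' theorem, almost surely
\begin{equation}\label{Wn}
d(W^n(x),W(x))\le e^{-3cn}\quad\text{for all large }n.
\end{equation}

\emph{Step 2: resampling the future.}
Given $x$, let $y^1,y^2,\dots$ be independent with law $m(\,\cdot\mid\cP)(x)$. Each $y^j$ has law $m$ and the same past as $x$. Put $Q_k=\frac1k\sum_{j\le k}\Pi(y^j)$. Almost surely $U(x)\subset\ker Q_k$ and $Q_k\to Q(x)$. Hence
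\[ \varepsilon_k:=\Pr(\ker Q_k\ne U(x))\to0. \]

Let $Z_{k,n}=(y^j_0,\dots,y^j_{n-1})_{j\le k}$. Form $Q_{k,n}$ as $Q_k$, with $W^n$ in place of $W$. Let $U_{k,n}$ be spanned by its eigenvectors for the $\dim U$ smallest eigenvalues. This is a function of $Z_{k,n}$. For fixed $k$, \eqref{Wn} gives $\|Q_{k,n}-Q_k\|\le e^{-3cn}$ eventually. On the event $\ker Q_k=U$ we therefore have $d(U_{k,n},U)=O(e^{-3cn})$, with a random constant. So
\[ \limsup_{n}\Pr\big(d(U_{k,n},U)>e^{-2cn}\big)\le\varepsilon_k. \]
On the other hand $H(Z_{k,n}\mid x)=knh(m)$. Since $H(x_0)<\infty$, for fixed $k$ the mutual information satisfies
\[ I(Z_{k,n};x)\le k\big(H(x_0,\dots,x_{n-1})-nh(m)\big)=o(n). \]
Let $k=k(n)$ tend to infinity slowly enough. We obtain discrete variables $Z^n$, and subspaces $U^n$ that are functions of $Z^n$, such that
\begin{equation}\label{Zn}
I(Z^n;x)=o(n),\qquad\Pr\big(d(U^n,U)>e^{-2cn}\big)\to0.
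\end{equation}

\emph{Step 3: pulling back.}
Choose $\delta>0$ with $\delta\int\log(\|F\|\|F^{-1}\|)\,dm<c$, and put $N=\lfloor\delta n\rfloor$. By the chain rule,
\[ \sum_{j=0}^{N-1}I(Z^n;x_{-j-1}\mid\cF_{-j})=H(Z^n\mid\cF_0)-H(Z^n\mid\cF_{-N})\le I(Z^n;x). \]
So there are integers $j=j(n)<N$ with $I(Z^n;x_{-j-1}\mid\cF_{-j})\to0$.

The matrix $B=\rho(x_{-1}\cdots x_{-j})$ is $\cF_{-j}$-measurable, and $B^{-1}U(x)=U(T^{-j}x)$. By Birkhoff's theorem, $\|B\|\|B^{-1}\|\le e^{cn}$ with probability tending to one. Thus \eqref{Zn} shows that $d(B^{-1}U^n,U(T^{-j}x))\to0$ in probability.

Let $\cQ$ be a finite partition of the Grassmannian whose boundaries are null for the law of $U$. Let $\alpha_n$ be the cell of $U(T^{-j}x)$ and $\alpha'_n$ the cell of $B^{-1}U^n$. Then $\Pr(\alpha_n\ne\alpha_n')\to0$, so $H(\alpha_n\mid\alpha'_n)\to0$. Since $\alpha'_n$ is determined by $Z^n$ and $\cF_{-j}$, stationarity gives
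\begin{align*}
I(\cQ(U);x_{-1}\mid\cF)&=I(\alpha_n;x_{-j-1}\mid\cF_{-j})\\
&\le I(Z^n;x_{-j-1}\mid\cF_{-j})+H(\alpha_n\mid\alpha'_n)\longrightarrow0.
\end{align*}
Refining $\cQ$, we see that $U$ and $x_{-1}$ are independent given $\cF$. Lemma~\ref{step}, applied to $\nu=\delta_U$, completes the proof. \qed

\section{Coprime Gregs}\label{s:cop}

In this section the Greg is coprime.

\subsection{Basic properties}
\begin{lemma}\label{const}
An equivariant map $f$ to a standard Borel $\Gamma$-space that is both $\cP$- and $\cF$-measurable is a.e.\ equal to a fixed point. Moreover, $m$ is ergodic and $\Gamma$ acts ergodically on $E$.
\end{lemma}

\begin{proof}
The $\Gamma$-map $\widetilde f$ factors through $E_-$ and $E_+$. It is therefore constant, its value is a fixed point, and $f(x)=g^{-1}\widetilde f(x,g)$ has the same value. By Lemma~\ref{iso}, this applies to $T$-invariant functions on $X$. These are the same as $\Gamma$-invariant functions on $E$.
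\end{proof}

\begin{lemma}\label{perm}
The image of the Greg in a quotient of $\Gamma$ by a closed normal subgroup is coprime. Every open subgroup $\Gamma_1$ of finite index carries a coprime Greg for which $\rho|_{\Gamma_1}$ has the same exponents as $\rho$, for all integrable $\rho$. Both constructions preserve finiteness of the first moment.
\end{lemma}

\begin{proof}
For a quotient, functions common to the ideal past and future pull back to such functions on $X\times\Gamma$.

For $\Gamma_1$, choose a section $s:\Gamma/\Gamma_1\to\Gamma$. Give $X\times\Gamma/\Gamma_1$ the product of $m$ and the uniform measure. Consider the transformation $(x,c)\mapsto(Tx,x_0c)$, with increment $s(x_0c)^{-1}x_0s(c)\in\Gamma_1$. The new products differ from $w_n$ by factors from a finite set, and $\Gamma_1$ is undistorted when $\Gamma$ is compactly generated. This gives the claims on exponents and moments.

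The map $(x,c,g)\mapsto(x,gs(c)^{-1})$ identifies $X\times\Gamma/\Gamma_1\times\Gamma_1$ with $X\times\Gamma$, and intertwines the two transformations $\widetilde T$. Under it, the new past together with $g$ is a function of the old past together with $gs(c)^{-1}$. The same holds for the futures. So a common function for the new Greg is one for the old Greg, and is constant.
\end{proof}

\subsection{Zero-one laws}
The rest of this section is used only for Theorem~\ref{A}(1).

\begin{lemma}\label{01}
Let $\mathcal L$ be a $\Gamma$-invariant family of measurable subsets of $E$. Suppose there is a non-null set $A$ such that every member of $\mathcal L$ contains $A$ or misses $A$, modulo null sets. Then every member is null or conull.
\end{lemma}

\begin{proof}
The $\sigma$-algebra generated by $\mathcal L$ has the same property, so its smallest element containing $A$ is an atom. Its atoms form a countable set on which $\Gamma$ acts continuously, and their union is conull by ergodicity. We obtain a $\Gamma$-map from $E$ onto this set. The corresponding equivariant map on $X$ is $\cP$- and $\cF$-measurable, by Lemma~\ref{iso} with the discrete metric. By Lemma~\ref{const} there is just one atom.
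\end{proof}

\begin{prop}\label{linear}
Let $\xi$ be an equivariant field of subspaces in a representation $V$ of $\Gamma$.
\begin{enumerate}
\item For every subspace $N\subset V$, the set $\{\widetilde\xi\subset N\}$ is null or conull. It is null if $V$ is irreducible, $\xi\ne0$ and $N\ne V$.
\item Assume partial independence. If $\xi$ is $\cP$-measurable and lies in an $\cF$-measurable equivariant subspace $\Theta$, then $\xi\subset N_0\subset\Theta$ a.e.\ for some $\Gamma$-invariant subspace $N_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $N_0$ of least dimension such that $A=\{\widetilde\xi\subset N_0\}$ is non-null. Each set $\{\widetilde\xi\subset N\}$ contains or misses $A$, so Lemma~\ref{01} applies. Then $N_0$ is the smallest subspace containing $\widetilde\xi$ a.e., so it is invariant. This proves (1).

In (2), the relation $\widetilde\xi(e_-)\subset\widetilde\Theta(e_+)$ holds $\eta$-a.e., hence on a set of positive $\eta_-\times\eta_+$ measure. By Fubini's theorem and (1), $N_0\subset\widetilde\Theta(e_+)$ on a non-null set. This set is invariant, hence conull.
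\end{proof}

We also need a version for equations that are not algebraic. Let $V_1,\dots,V_l$ be irreducible representations of $\Gamma$, and let $c_1,\dots,c_l\in\R$. The group
\[ D=\Big\{t\in(\R^\times)^l:\sum c_j\log|t_j|=0\Big\} \]
acts by scalars on tuples of non-zero vectors or covectors. For such tuples put $u(f,v)=\sum c_j\log|f_j(v_j)|$, whenever all $f_j(v_j)\ne0$. This number depends only on the classes of $f$ and $v$ modulo $D$.

\begin{prop}\label{log}
Let $v:E\to\prod(V_j\setminus0)$ be measurable and a $\Gamma$-map modulo $D$. For every tuple $f$ of non-zero covectors, the set $\{e:u(f,v(e))=0\}$ is null or conull.
\end{prop}

\begin{proof}
These sets form a $\Gamma$-invariant family, and $u(f,v)$ is defined a.e.\ by Proposition~\ref{linear}(1). Choose a real analytic embedding $s$ of an open ball $B\subset\R^k$ into $\prod V_j$ such that $A=v^{-1}(s(B))$ is non-null, with $k\ge0$ minimal.

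Suppose that $u(f,v)=0$ on a non-null subset of $A$. Put $g_j=f_j\circ s_j$, let $B'$ be the set where all $g_j\ne0$, and let $\psi=\sum c_j\log|g_j|$ on $B'$. The zeros of a non-zero analytic function on a connected open set are covered by countably many analytic submanifolds of lower dimension. By minimality of $k$, $\psi$ vanishes identically on some component of $B'$.

Join a point of that component to any other point of $B'$ by a segment. Along the segment, $\sum c_jg_j'/g_j$ is meromorphic and vanishes near the initial point, so it vanishes identically. Near a zero $t_0$ of some $g_j$, the function $\psi$ is $C\log|t-t_0|$ plus an analytic function, where $C$ is the residue of this sum. Hence $C=0$, and $\psi$ extends analytically along the segment. It follows that $\psi=0$ on all of $B'$, so $u(f,v)=0$ a.e.\ on $A$. Now apply Lemma~\ref{01}.
\end{proof}

\section{The representation variety}\label{s:rep}

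The obstacle to continuity at a reducible representation is an invariant subspace with small exponents. We remove it by changing the norms along the approximating sequence. By \emph{constituents} we mean Jordan--H\"older factors.

\begin{prop}\label{ribet}
Let $\Gamma$ be finitely generated, let $\rho_i\to\rho$ in $\Hom(\Gamma,\GL_d(\R))$, and let $S$ be a constituent of $\rho$. Along a subsequence there are non-zero quotients $\rho_i'$ of $\rho_i$ which, in suitable bases, converge to a representation $\rho'$ whose irreducible subrepresentations are all isomorphic to $S$.
\end{prop}

\begin{proof}
We extend representations to the group algebra $\R\Gamma$. Given finitely many non-isomorphic simple finite-dimensional modules, the Chinese remainder theorem provides an element of $\R\Gamma$ acting as $1$ on one of them and as $0$ on the others.

\emph{A bounded spanning set.}
Let $B_n$ be the ball of radius $n$ in $\Gamma$. Assign a $d\times d$ matrix of indeterminates to each element of $B_1$, and let $R$ be the real polynomial ring in these indeterminates. The $R$-submodules of $\operatorname{Mat}_d(R)$ spanned by the words of length at most $n$ stabilize, because $R$ is Noetherian. Specializing, we find $N$ such that
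\begin{equation}\label{span}
\rho_i(\gamma)=\sum_{\gamma'\in B_N}c_i(\gamma,\gamma')\rho_i(\gamma')\qquad(\gamma\in B_{N+1}),
\end{equation}
with coefficients bounded independently of $i$.

\emph{An idempotent.}
Let $p\in\R\Gamma$ act as $1$ on $S$ and as $0$ on the constituents of $\rho$ not isomorphic to $S$. The characteristic polynomial of $\rho(p)$ is $(z-1)^rz^{d-r}$ with $r\ge1$. For large $i$, that of $\rho_i(p)$ is a product of coprime real polynomials $a_i\to(z-1)^r$ and $b_i\to z^{d-r}$. Let $q_i$ be the polynomial of degree less than $d$ that is $1$ modulo $a_i$ and $0$ modulo $b_i$. Put $p_i=q_i(p)$.

Then $P_i=\rho_i(p_i)$ is a non-zero idempotent. The elements $p_i$ converge, in a finite-dimensional subspace of $\R\Gamma$, to an element $p_\infty$. This element annihilates every constituent of $\rho$ not isomorphic to $S$.

\emph{The new norms.}
Define Euclidean seminorms on $\R^d$ by
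\[ \|v\|_i^2=\sum_{\gamma\in B_N}\|P_i\rho_i(\gamma)v\|^2. \]
By \eqref{span}, $\|\rho_i(s)v\|_i\le C\|v\|_i$ for $s\in B_1$, with $C$ independent of $i$. So the null space of $\|\cdot\|_i$ is a proper invariant subspace. Let $\rho_i'$ be the quotient representation, written in an orthonormal basis. The generators and their inverses have bounded images. Along a subsequence the dimension is constant and $\rho'_i\to\rho'$.

Keeping only the term of the identity element in the seminorm, and using $P_i^2=P_i$, we get $\|\rho_i(p_i\gamma)v\|_i\ge\|P_i\rho_i(\gamma)v\|$. Square, sum over $\gamma$ and pass to the limit:
\[ \sum_{\gamma\in B_N}\|\rho'(p_\infty\gamma)v\|^2\ge\|v\|^2. \]
Hence $p_\infty$ annihilates no non-zero subrepresentation of $\rho'$.

It remains to show that every constituent $S'$ of $\rho'$ is a constituent of $\rho$. Otherwise take $a\in\R\Gamma$ acting as $1$ on $S'$ and as $0$ on all constituents of $\rho$. Then $\rho(a)$ is nilpotent, so the spectral radius of $\rho_i(a)$ tends to zero, and so does that of its quotient $\rho_i'(a)$. But $\rho'(a)$ has the eigenvalue $1$, a contradiction.
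\end{proof}

\section{Proofs of the main results}\label{s:main}

The proof of continuity has three parts.
\begin{itemize}
\item Proposition~\ref{ribet} produces a limit with no slow invariant subspace.
\item By Theorem~\ref{C} and coprimality, this limit has no slow subspace determined by the past.
\item Limits of equivariant measures determined by the past are again determined by the past. By Lemma~\ref{lower}, they realize the top exponent.
\end{itemize}

\subsection{Proof of Theorem~\ref{B}}
Using exterior powers, it suffices to treat $\lambda_1$. Put $\lambda=\lambda_1(m,\rho)$. Convergence of the first moments makes $\ell(x_0)$ uniformly integrable under the $m_i$. Also $\log\|\rho_i(\gamma)^{\pm1}\|\le C\ell(\gamma)$. Each integral in \eqref{inf} therefore converges, and $\limsup\lambda_1(m_i,\rho_i)\le\lambda$. For the opposite inequality we may pass to subsequences freely.

Choose $C'$ with $\sum_\gamma e^{-C'\ell(\gamma)}<\infty$. For $0\le p\le1$ we have
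\begin{equation}\label{tail}
-p\log p\le C'\ell(\gamma)p+e^{-C'\ell(\gamma)}.
\end{equation}
Summing over $\gamma$ with $p=m(x_0=\gamma)$ shows that $H_m(x_0)<\infty$.

Let $S$ be a constituent of $\rho$ with top exponent $\lambda$. Take $\rho_i'\to\rho'$, acting on a space $V$, from Proposition~\ref{ribet}. Consider $U_\lambda\subset W_\lambda$ for $(m,\rho')$. By Theorem~\ref{C} and Lemma~\ref{const}, $U_\lambda$ is a constant invariant subspace. If it were non-zero, it would contain a copy of $S$, and hence a vector of exponent $\lambda$ for a.e.\ $x$. Thus $U_\lambda=0$.

Choose $\cP$-measurable equivariant maps $\nu_i:X\to\Prob(\PP V)$ for $(m_i,\rho_i')$. The measures $M_i=\int\delta_x\times\nu_i(x)\,dm_i$ are tight, so we may assume $M_i\to M$. The limit projects to $m$ and is invariant under the skew product of $\rho'$. Uniform integrability gives $\Phi(\rho_i',M_i)\to\Phi(\rho',M)$.

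Under $M_i$, the variables $v$ and $x_0$ are independent given $\cP$. Hence, for any $k$ and any finite partition $\cQ$ of $\PP V$ with $M$-null boundaries,
\[ H_{M_i}(x_0\mid x_{-k},\dots,x_{-1},\cQ(v))\ge H_{M_i}(x_0\mid\cP,v)=h(m_i). \]
The left side is a difference of two entropies of countable partitions. Their series converge termwise as $i\to\infty$. Their tails are uniformly small, by uniform integrability and \eqref{tail} applied to tuples. So we may let $i\to\infty$. Then let $k\to\infty$ and refine $\cQ$, to obtain
\[ H_M(x_0\mid\cP,v)\ge h(m)=H_M(x_0\mid\cP). \]
Thus $v$ and $x_0$ are independent given $\cP$ under $M$. By Lemma~\ref{step}, the disintegration of $M$ is $\cP$-measurable. Now \eqref{furst} and Lemma~\ref{lower} give
\[ \lambda_1(m_i,\rho_i)\ge\lambda_1(m_i,\rho'_i)\ge\Phi(\rho'_i,M_i)\longrightarrow\Phi(\rho',M)\ge\lambda. \]
This proves Theorem~\ref{B}. \qed

\subsection{Proof of Theorem~\ref{A}(2) -- continuity}
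By \S\ref{s:ss} it suffices to show that, if $\rho_i\to\rho$ in $\Hom(\Gamma,\GL_d(\mathbb C))$, then $\lambda_1(\rho_i)\to\lambda_1(\rho)$ along a subsequence. For discrete $\Gamma$ this follows from Theorem~\ref{B}, viewing $\mathbb C^d$ as $\R^{2d}$. We reduce the general case to this one, using Lemma~\ref{perm} whenever we change the group.

The $\rho_i$ are equicontinuous, so $\Gamma/\bigcap\ker\rho_i$ has no small subgroups. A locally compact group with no small subgroups is a Lie group \cite{Yam}. We may thus assume that $\Gamma$ is a Lie group. Then $\Gamma/\Gamma^\circ$ is discrete and finitely generated.

By Clifford's theorem, each constituent of $\rho_i$ is a direct sum of at most $d$ isotypic components for $\Gamma^\circ$, which $\Gamma$ permutes. Only finitely many subgroups of index at most $d$ contain $\Gamma^\circ$. Replace $\Gamma$ by their intersection. Now every constituent of every $\rho_i$ is $\Gamma^\circ$-isotypic.

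After unitary conjugations and passage to a subsequence, the $\rho_i$ are block triangular with irreducible diagonal blocks of fixed sizes, and converge to a conjugate of $\rho$. It suffices to treat each diagonal block. So we assume that $\rho_i|_{\Gamma^\circ}$ is isotypic.

By Lie's theorem, the radical of $\operatorname{Lie}(\Gamma)$ then acts by scalars. The traceless part $\sigma_i$ of $d\rho_i$ is therefore a representation of the semisimple quotient of $\operatorname{Lie}(\Gamma)$, and $\sigma_i\to\sigma$. Representations of a semisimple Lie algebra are locally rigid: $\sigma_i=c_i\sigma c_i^{-1}$ for large $i$, with $c_i\to1$ (Whitehead's lemma and \cite{NR}). After conjugating, we have $\sigma_i=\sigma$.

As $\sigma$ is isotypic, we can write $\mathbb C^d=V'\otimes V''$ so that the unital algebra generated by its image is $\End(V')\otimes1$. Conjugation by $\rho_i(\gamma)$ sends $\sigma(Y)$ to $\sigma(\operatorname{Ad}(\gamma)Y)$, independently of $i$. Hence, modulo scalars,
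\[ \rho_i=\alpha\otimes\beta_i,\qquad\rho=\alpha\otimes\beta. \]
Here $\alpha:\Gamma\to\PGL(V')$ is fixed, and $\beta_i\to\beta$ in $\Hom(\Gamma/\Gamma^\circ,\PGL(V''))$.

Use a tensor product Hermitian norm, and represent projective transformations by matrices with $|\det|=1$. Then
\[ \log\|\rho_i(w_n)\|=\log\|\alpha(w_n)\|+\log\|\beta_i(w_n)\|+\tfrac1d\log|\det\rho_i(w_n)|. \]
The growth rate of the first term does not depend on $i$. That of the third converges, by dominated convergence. For the second, put $k=\dim V''$. The map $b\mapsto b^{\otimes k}/\det b$ is a linear representation of $\PGL(V'')$, with norm $\|b\|^k$ when $|\det b|=1$. So the growth rate of the second term converges, by Theorem~\ref{B} for $\Gamma/\Gamma^\circ$. \qed

\subsection{Proof of Theorem~\ref{A}(1) -- the limit cone}
By Zariski density, the representations $V_j$ of \S\ref{s:ss} are irreducible under $\Gamma$.

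\emph{Step 1: the top exponent on each $V=V_j$ is simple.}
Let $Y(x)$ be the top Oseledets space, let $W=W_{\lambda_1}$, and let $\pi:V\to V/W(x)$ be the projection. Suppose that $r=\dim Y\ge2$. Choose equivariant probability measures $\nu(x)$ on $\PP Y(x)$. Theorem~\ref{IP}, applied to $Y$ and to $V/W$, shows that $\nu$ is $\cP$-measurable and that $\pi_*\nu$ is $\cF$-measurable.

We attach to $\nu$ a line $\theta(\nu)$ in a tensor space $\Psi(Y)$. There are two cases.
\begin{enumerate}
\item[(a)] Some proper subspace has positive mass. Let $s$ be the least dimension of such a subspace, and let $D_1,\dots,D_k$ be the $s$-dimensional subspaces of maximal mass. Put $\Psi=\Sym^k\wedge^s$, and let $\theta(\nu)$ be spanned by the product of their Pl\"ucker vectors.
\item[(b)] Every proper subspace is null. Consider $q\mapsto\int\log(q(v)/\|v\|^2)\,d\nu$ on positive quadratic forms of determinant one, as in \cite{Tyl}. Take a geodesic $q_t(v)=\sum e^{a_it}v_i^2$, with $\sum a_i=0$ and $a\ne0$. Since all $v_i\ne0$ a.e., the function is strictly convex along it, with asymptotic slope $\max a_i>0$. So it has a unique minimizer. Put $\Psi=\Sym^2$, and let $\theta(\nu)$ be spanned by the dual form, a definite tensor of rank $r$.
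\end{enumerate}
The construction is Borel and commutes with linear isomorphisms. By ergodicity, the case and the numbers $s,k$ do not depend on $x$.

The line $\theta(\nu)\subset\Psi(V)$ is equivariant and $\cP$-measurable. It lies in the equivariant $\cF$-measurable subspace $\Psi(\pi)^{-1}\theta(\pi_*\nu)$. By Proposition~\ref{linear}(2), a $\Gamma$-invariant subspace lies between them. It is $G$-invariant by Zariski density. So, for a typical $x$ that we now fix,
\begin{equation}\label{inc}
\Psi(\pi g)\,\theta(\nu)\subset\theta(\pi_*\nu)\qquad(g\in G).
\end{equation}

In case (a), $\pi g$ is injective on $Y$ for $g$ near the identity. By unique factorization in the symmetric algebra, $\pi gD_1$ is one of the $\pi D_i$, and by continuity it is $\pi D_1$. Thus $gD_1\subset D_1+W\ne V$ for $g$ near the identity, and by analyticity for all $g\in G$. This contradicts irreducibility.

In case (b), \eqref{inc} extends to the closure of $\R G$ in $\End(V)$. By proximality this closure contains an operator $p$ of rank one. Multiplying it on both sides by elements of $G$, we may assume by irreducibility that $\pi p|_Y\ne0$. Then $\Psi(\pi p)\theta(\nu)$ is spanned by a tensor of rank one, whereas $\theta(\pi_*\nu)$ is spanned by one of rank $r\ge2$. This contradiction completes Step 1.

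\emph{Step 2: a boundary point gives a coboundary.}
By Theorem~\ref{benoist}, $\Lambda(\rho)\in L_\rho$. Suppose it lies on the boundary. Then some non-zero functional $\varphi=\sum c_j\chi_j$ is non-negative on $L_\rho$ and vanishes at $\Lambda(\rho)$. By the same theorem, $\varphi\circ\kappa$ is bounded below on $\rho(\Gamma)$.

Let $v_j(x)$ be a $\cP$-measurable unit vector in the top line of $V_j$. Let $f_j(x)$ be an $\cF$-measurable unit covector vanishing on the slow hyperplane. Put
\[ \psi(x)=\sum c_j\log\|F(x)v_j(x)\|,\qquad\psi'(x)=\sum c_j\log\|f_j(Tx)\circ F(x)\|. \]
Then $\int\psi\,dm=\varphi(\Lambda(\rho))=0$. By Step 1, the ratio $\|F_n(x)\|_{V_j}/\|F_n(x)v_j(x)\|$ is bounded in $n$ for a.e.\ $x$. So the Birkhoff sums of $\psi$ satisfy $\psi_n(x)=\varphi(\kappa(F_n(x)))+O_x(1)$, and $b=\inf_{n\ge0}\psi_n$ is finite a.e.

The function $\psi+b\circ T-b$ is non-negative. By recurrence, its Birkhoff sums are $o(n)$ along a subsequence. It therefore vanishes, that is, $\psi=b-b\circ T$.

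Let $\delta(x)=u(f(x),v(x))$, in the notation of Proposition~\ref{log}. Evaluating $f_j(Tx)(F(x)v_j(x))$ in two ways gives $\psi+\delta\circ T=\psi'+\delta$. Thus $\psi'=b'-b'\circ T$, where $b'=b-\delta$. By Lemma~\ref{iso}, applied to translations of $\R$, the function $b$ is $\cP$-measurable and $b'$ is $\cF$-measurable.

\emph{Step 3: the contradiction.}
Say $c_1\ne0$. Multiply $v_1$ by $e^{-b/c_1}$ and $f_1$ by $e^{b'/c_1}$. The two coboundary equations say that $v$ and $f$ are now equivariant modulo $D$. Moreover
\[ u(f(x),v(x))=\delta-b+b'=0. \]
We obtain $\Gamma$-maps $\widetilde v$ on $E_-$ and $\widetilde f$ on $E_+$, modulo $D$, with $u(\widetilde f,\widetilde v)=0$ $\eta$-a.e. By partial independence and Fubini's theorem, there is a fixed tuple $f^0$ such that $u(f^0,\widetilde v)=0$ on a non-null set. By Proposition~\ref{log}, this holds a.e. Hence $u(f^0,\gamma\widetilde v)=0$ a.e.\ for every $\gamma\in\Gamma$.

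Let $\rho(\gamma)$ be loxodromic, with attracting eigenvectors $a_j\in V_j$. By Zariski density, choose $\gamma'$ with $f^0_j(\gamma'a_j)\ne0$ for all $j$. By Proposition~\ref{linear}(1), almost surely no $\widetilde v_j$ lies in the repelling hyperplane of $\gamma$. Therefore
\[ 0=\lim_{n\to\infty}\tfrac1n\,u(f^0,\gamma'\gamma^n\widetilde v)=\varphi(\kappa_\infty(\rho(\gamma))). \]
So $\varphi$ vanishes on $L_\rho$, which has non-empty interior. This contradiction proves that $\Lambda(\rho)$ is interior to $L_\rho$.

\emph{Step 4: uniformly integrable families.}
Let $\rho_i\to\rho$ in such a family, and work in $V=V_j$. By Proposition~\ref{linear}(2) and irreducibility, $U_{\lambda_1}=0$ for $\rho$. Choose $\cP$-measurable equivariant maps $\nu_i$ for $\rho_i$. A weak* limit $\nu$ of a subsequence is $\cP$-measurable and equivariant for $\rho$. For the associated measures, uniform integrability gives $\Phi(\rho_i,M_i)\to\Phi(\rho,M)$. Thus \eqref{furst} and Lemma~\ref{lower} give lower semicontinuity of $\lambda_1$ at $\rho$. Upper semicontinuity follows from \eqref{inf}. \qed

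\subsection{Proof of Theorem~\ref{A}(3) -- positivity of the drift}
Let $P<G$ be a minimal parabolic subgroup, and embed $G/P$ equivariantly in the projective space of a representation of $G$. If $\Lambda(\rho)=0$, all exponents in this representation vanish. Choose an equivariant map $X\to\Prob(G/P)$. It is $\cP$- and $\cF$-measurable by Theorem~\ref{IP}. By Lemma~\ref{const}, $\rho(\Gamma)$ fixes a probability measure on $G/P$. The stabilizer of such a measure is a compact extension of a solvable group \cite[3.2.22]{Zim}. \qed

\section{Examples}\label{s:ex}

\subsection{Coprimality does not imply simplicity}\label{ex:wall}
Let $\Gamma$ be a cocompact lattice in $G=\SL_3(\R)$, and let $a=\exp(\xi)$ with $0\ne\xi\in\fa^+$. Choose a bounded fundamental domain $\Omega$ for $G/\Gamma$ whose boundary lies in finitely many compact smooth hypersurfaces. Give it normalized Haar measure. The equation $az=(Tz)w(z)$, with $Tz\in\Omega$ and $w(z)\in\Gamma$, defines a finite-valued Greg. Since $w_n(z)=(T^nz)^{-1}a^nz$, the Zariski dense inclusion $\Gamma\to G$ has spectrum $\xi$.

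We claim that this Greg is coprime. The map $(z,g)\mapsto y=zg^{-1}$ identifies $\Omega\times\Gamma$ with $G$, and $\widetilde T$ with $y\mapsto ay$. Define $\gamma_n(y)\in\Gamma$ by $a^ny\in\Omega\gamma_n(y)$. On a conull set, a function of the ideal future depends only on the tail of $(\gamma_n(y))_{n\ge0}$.

Let $u$ belong to the horospherical group contracted by $a$. For $y\in\Omega$, the measure of the set where $\gamma_n(uy)\ne\gamma_n(y)$ decays exponentially in $n$. By the Borel--Cantelli lemma and right $\Gamma$-equivariance, the two sequences agree eventually for a.e.\ $y\in G$. So functions of the ideal future are $u$-invariant. In the same way, functions of the ideal past are invariant under the expanded horospherical group. These two groups generate $G$, which proves the claim.

If $\xi$ lies on a wall, the spectrum is not simple. By Theorem~\ref{A}(1), the Greg is then not partially independent.

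\subsection{The first moment cannot be lowered}
In this example and the next, $\Gamma$ is free on $a,b$. We put $\rho_\theta(a)=\operatorname{diag}(2,\frac12)$, and $\rho_\theta(b)=R_\theta$ is the rotation by $\theta$. As in Kifer's example \cite{Kif}, the exponent will drop because the axes are occasionally exchanged.

We choose $N_k$, $n_k$ and $\theta_k$ inductively for $k\ge1$. Let $N_k\geq1$ be a common multiple of the orders of $R_{\theta_j}$, $j<k$. Take $n_k\ge\max(N_k,2^{k+1})$, and $\theta_k\in\pi\mathbb Q$ with $|4^{n_k}N_k\theta_k-1|\le4^{-n_k}$. Put
\[ s_k=a^{n_k}b^{N_k}a^{-n_k},\qquad t_k=a^{-n_k}b^{N_k}a^{n_k},\qquad r_k=s_kt_ks_k. \]
Up to an error $O(4^{-n_k})$,
\[ \rho_{\theta_k}(r_k)=\begin{pmatrix}1&-1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&-1\\0&1\end{pmatrix}=R_{\pi/2}. \]
For $j>k$ we have $\rho_{\theta_k}(r_j)=1$. Taking $n_k$ large, we also ensure $\|\rho_{\theta_k}(r_j)-1\|\le2^{-n_k}$ for $j<k$.

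Consider the i.i.d.\ walk with
\[ \mu(a)=\tfrac14,\quad\mu(a^{-1})=\tfrac18,\quad\mu(b^{\pm1})=\tfrac1{16},\quad\mu(r_k)=1/n_k, \]
and the remaining mass at the identity. Its support generates $\Gamma$ as a semigroup, so it is Apafic (cf.\ \cite[\S1.2]{BF}). Since $\ell(r_k)\le9n_k$, it has finite moments of all orders $p<1$. The representations $\rho_{\theta_k}\to\rho_0$ are uniformly bounded on its support, and $\lambda_1(\rho_0)=\frac18\log2$.

Put $n=\lfloor n_k/2\rfloor$. In $\rho_{\theta_k}(w_n)$, keep the factors coming from $a^{\pm1}$, replace those coming from $r_k$ by $R_{\pi/2}$, and replace all others by $1$. The error is $O(n3^n2^{-n_k})=o(1)$. The new product has logarithmic norm $|\sum_{i<n}\epsilon_i\zeta_i|\log2$. Here $\zeta_i=\pm1$ if $x_i=a^{\pm1}$, and $\zeta_i=0$ otherwise, while the sign $\epsilon_i$ changes at each occurrence of $r_k$.

The expected number of sign changes is at most $\frac12$. By the law of large numbers, $\sum\epsilon_i\zeta_i=\frac18\sum\epsilon_i+o(n)$ in probability. With probability bounded away from zero there is exactly one change, in the middle third, and then $|\sum\epsilon_i|\le n/3+O(1)$. Thus \eqref{inf} gives
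\[ \limsup_{k\to\infty}\lambda_1(\rho_{\theta_k})<\lambda_1(\rho_0). \]

\subsection{Ergodicity does not imply continuity}
Define words $u_1=a$ and $u_{k+1}=u_k^{N_k}b^{n_k}$ as follows. Given $u_k$, choose $n_k\ge k$ so large that $\operatorname{tr}\rho_{\pi/n_k}(u_k)>2$. For any $N_k\ge1$, the trace of $\rho_\theta(u_{k+1})$ is then positive at $\theta=0$ and negative at $\theta=\pi/n_k$. So it vanishes at some $\theta_k\in(0,\pi/n_k)$, and $\rho_{\theta_k}(u_{k+1})$ has order four.

Let $m_k$ be the periodic measure given by $u_k$, read from right to left. Then $\lambda_1(m_{k+1},\rho_{\theta_k})=0$. By \eqref{inf}, $m_{k+1}$ has a closed neighborhood, among invariant measures on $\{a,b\}^\Z$, on which $\lambda_1(\cdot,\rho_{\theta_k})\le1/k$.

As $N_k\to\infty$, the measure $m_{k+1}$ tends to $m_k$. We can therefore choose the $N_k$ successively so large that the $m_k$ converge to a measure $m$ in all of these neighborhoods, with $m(x_0=a)\ge\frac12$. The measure $m$ comes from a rank one cutting and stacking construction with spacers $b$, so it is ergodic. We have $\theta_k\to0$ and $\lambda_1(m,\rho_{\theta_k})\to0$, while $\lambda_1(m,\rho_0)\ge\frac12\log2$.

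\end{document}
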